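\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\BF}{{\mathbb{F}}}
\newcommand{\BL}{{\mathbb{L}}}
\newcommand{\BN}{{\mathbb{N}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\EE}{{\mathcal{E}}}
\newcommand{\WW}{{\mathcal{W}}}
\newcommand{\UU}{{\mathcal{U}}}
\newcommand{\se}{{\mathsf{e}}}
\newcommand{\sff}{{\mathsf{f}}}
\newcommand{\bg}{{\mathbf{g}}}
\newcommand{\hh}{{\widehat h}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dep}{\operatorname{dep}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

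\begin{document}

\title{Uniform dimension expansion in linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated Zariski dense subgroup of a simple
algebraic group in characteristic zero expands the subspaces of an
irreducible representation, up to half the dimension, by a definite
factor. The factor depends neither on the generating set nor on the
representation, as long as the non-zero coordinates of the highest
weight remain comparable. For $\SL_2$ this covers all irreducible
representations. The result strengthens the uniform non-amenability of
linear groups in characteristic zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A set $S$ of invertible operators on a finite dimensional space $V$ is
an {\it $\epsilon$--dimension expander} if for every subspace $W$ with
$\dim W\le\frac12\dim V$ there is $s\in S$ such that
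$$
 \dim(W+sW)\ge(1+\epsilon)\dim W .
$$
This notion, due to Wigderson (see \cite{LZ}), is the linear form of
the isoperimetric inequality $|A\cup sA|\ge(1+\epsilon)|A|$. Breuillard
and Gelander \cite{BG} deduced from their uniform Tits alternative that
the finite subsets $A$ of a finitely generated, non-virtually solvable
linear group satisfy the latter inequality with an $\epsilon$ that is
independent of the generating set. That result concerns small subsets
of an infinite space. One would like to keep the uniformity while
expanding up to half of a finite space. For the finite quotients
$G(\BF_p)$ this is a well known conjecture, established for almost all
primes in \cite{BB2}. For the unitary representations of a dense
subgroup of a compact Lie group, a spectral gap uniform in the
generating set is impossible \cite{GZ}. We show that for subspaces the
uniformity does hold.

Let $G$ be a simply connected almost simple algebraic group over an
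algebraically closed field $\BF$ of characteristic zero. Call a dominant
weight $\lambda\neq0$ {\it $M$--balanced} if its non-zero coordinates in
the basis of fundamental weights are within a factor $M$ of one another.
Our main result is the following:

\begin{thm}\label{thm1}
Let $\Gamma\le G(\BF)$ be finitely generated and let $M\ge1$. There is
$\epsilon=\epsilon(\Gamma,M)>0$ such that every finite set
$S\subset\Gamma$ generating a Zariski dense subgroup of $G$ is an
$\epsilon$--dimension expander on every irreducible representation of
$G$ whose highest weight is $M$--balanced.
\end{thm}

Already $M=1$ covers all irreducible representations of $\SL_2$, the
forms of arbitrary degree in $d$ variables under $\SL_d$, and the
spherical harmonics. For general $G$, the proportion of dominant weights
in a large box that are not $M$--balanced is $O(1/M)$.

We regard $G$ as a Chevalley group over $\BZ$. For a finite set
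$S\subset G(\overline\BQ)$, let $\hh(S)$ be Breuillard's normalized
height, and let $w(S)$ be the weighted sum of $\log p/(p-1)$ over the
finite places where $S$ has joint spectral radius greater than one (see
Section \ref{sec:prelim}). A specialization argument brings Theorem
\ref{thm1} down to:

\begin{thm}\label{thm2}
There is $c=c(G,M)>0$ with the following property. Let
$S\subset G(\overline\BQ)$ be finite and symmetric, contain $1$, and
generate a Zariski dense subgroup. Then on every irreducible
representation with $M$--balanced highest weight, $S$ is an
$\epsilon$--dimension expander with
$$
 \epsilon=\frac{c}{1+w(S)/\hh(S)}.
$$
\end{thm}

In many cases the dependence on $\Gamma$ therefore disappears.

\begin{cor}\label{cor:absolute}
For a finite set $S$ generating a Zariski dense subgroup, one can take
the following values of $\epsilon$, with $c=c(G,M)>0$:
\begin{enumerate}
\item $c\,\big(1+\sum_{p\mid m}\frac{\log p}{p-1}\big)^{-1}$, if
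$S\subset G(\overline\BZ[1/m])$;
\item $c/[K:\BQ]$, if $S\subset G(K)$ for a number field $K$;
\item $c$, if $\tr\Ad(\gamma)$ is transcendental for some
$\gamma\in\langle S\rangle$.
\end{enumerate}
In particular one constant serves for all Zariski dense subgroups of
$G(\BQ)$ and of $G(\overline\BZ)$.
\end{cor}

Two earlier results come closest. First, Lubotzky and Zelmanov
\cite{LZ} derive dimension expansion from a unitary spectral gap.
Together with the theorems of Bourgain--Gamburd \cite{BoGa} and
Benoist--de Saxc\'e \cite{BdS}, this treats all irreducible
representations when $S$ has algebraic entries and generates a dense
subgroup of a compact form of $G$. The constant then depends on $S$,
and a group such as $\SL_2(\BZ)$ is not covered. Second, the
logarithmic escape from subvarieties of Becker and Breuillard
\cite{BB1} applies to every $S$. Used on a minor of the map
$W\to V/gW$, it gives $\epsilon\ge c/\log\dim V$. Theorem \ref{thm1}
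removes the logarithm. Dimension expanders with specially designed
generators were constructed in \cite{BY} and, by means of Wronskians,
in \cite{FG}.

\begin{rem}
Our results do not settle the uniform expansion conjecture for finite
groups, nor the spectral gap conjecture for compact groups. We also do
not know whether the dependence on $M$, or on $w(S)$, is necessary.
Characteristic zero is essential to our argument: symmetric powers in
characteristic $p$ can have invariant subspaces.
\end{rem}

The proof is modelled on the invariant measure argument of Furstenberg
\cite{Fu} and Shalom \cite{Sh}, carried out at all places of a number
field. A subspace $W$ has a Kempf--Ness function \cite{KN} at each
place, which records how the elements of $G$ distort volume on $W$. If
$W$ is almost invariant, this function is almost additive. We show, on
the other hand, that it grows in every direction. The two facts force
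long words in $S$ to be small at all places, contrary to the height gap
theorem \cite{Br1}. Heights are used in a similar way in
\cite{Br2,BB1}, where they locate a place suitable for ping-pong.

Section \ref{sec:energy} supplies the growth at the infinite places. It
rests on an isoperimetric inequality for projections, which may be
useful elsewhere. Let $U$ be a compact form of $G(\BC)$, let
$\xi_1,\ldots,\xi_q$ be an orthonormal basis of its Lie algebra, and
define the {\it energy} of an operator $\Pi$ on a unitary representation
by $\EE(\Pi)=\sum_a\|[\xi_a,\Pi]\|_{HS}^2$.

\begin{thm}\label{thm:iso}
Let $V$ be an irreducible unitary representation of $U$ whose highest
weight is $M$--balanced, with largest coordinate $n$. Every orthogonal
projection $\Pi$ of rank $j\le\frac12\dim V$ satisfies
$$
 \EE(\Pi)\ge c(G,M)\,nj.
$$
\end{thm}

The Poincar\'e inequality on $U$ gives only $\EE(\Pi)\ge cj$. The extra
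factor $n$ is what our argument needs, and it is sharp for the
projection onto a highest weight line.

In Section \ref{sec:growth} we prove the growth statement at all places.
At the finite ones we use a differential argument in the spirit of
Dwork and Robba \cite{DR}. In Section \ref{sec:test} we show that
boundedly many short words in $S$ detect this growth, and we prove
Theorem \ref{thm2}. Section \ref{sec:applications} gives applications to
polynomials, to Hilbert functions and to general linear groups.

\section{Some preliminaries}\label{sec:prelim}

Throughout, $c$ and $C$ are positive constants that depend only on $G$
and $M$ and may change from line to line. We fix a closed embedding
$G\le\SL_r$ over $\BZ$, a split maximal torus $T$ and a system of
positive roots. We write $q=\dim G$, $\WW$ for the Weyl group and $\rho$
for half the sum of the positive roots. Weights and coweights are
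regarded as vectors in one Euclidean space. As $\WW$ acts irreducibly,
\begin{equation}\label{eq:weyl}
 \max_{\sigma\in\WW}\langle\sigma\nu,\kappa\rangle\ge c|\nu||\kappa|.
\end{equation}
Equivalently, the convex hull of $\WW\kappa$ contains the ball of radius
$c|\kappa|$ about $0$.

\subsection{Heights}
Let $K$ be a number field. For a place $v$, let $|\cdot|_v$ extend the
usual absolute value of $\BQ_v$, let $d_v=[K_v:\BQ_v]/[K:\BQ]$, and let
$\BC_v$ be the completed algebraic closure of $K_v$. For finite $v$, its
valuation ring is $\OO_v$. Put
$$
 \iota_v=w_v=1\ \text{ if }v\mid\infty,\qquad
 \iota_v=0,\quad w_v=\frac{\log p}{p-1}\ \text{ if }v\mid p .
$$
Thus $|m!|_v^{-1}\le e^{mw_v}$ at finite places. For a finite set
$S\subset G(K)$, let $\|S\|_v$ be the largest standard operator norm of
its elements in $\SL_r$, and let $R_v(S)=\lim\|S^m\|_v^{1/m}\ge1$. Define
$$
 h(S)=\sum_vd_v\log\|S\|_v,\qquad \hh(S)=\sum_vd_v\log R_v(S),
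$$
$$
 w(S)=\sum_{v\nmid\infty,\ R_v(S)>1}d_vw_v .
$$
These numbers do not depend on $K$, and the last two are invariant under
conjugation. We will use the following result.

\begin{thm}[Breuillard \cite{Br1}; see also the introduction of \cite{BB1}]\label{thm:gap}
If a finite set $S\subset G(\overline\BQ)$ generates a Zariski dense
subgroup, then $\hh(S)\ge c$, and $h(gSg^{-1})\le C\hh(S)$ for some
$g\in G(\overline\BQ)$.
\end{thm}

\subsection{Volume functions}
Let $V$ be the irreducible representation with $M$--balanced highest
weight $\lambda$. Write $n$ for the largest coordinate of $\lambda$ and
$N=\dim V$. Let $x_0$ be a highest weight vector, $P$ the stabilizer of
its line, and $k=\dim G/P$. Weyl's dimension formula gives $N\ge cn^k$.

Let $\eta$ be the linear form with $\eta(x_0)=1$ that vanishes on the
other weight spaces, and let $\UU_\BZ$ be the Kostant form of the
enveloping algebra. The lattice
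$$
 V_\BZ=\{x\in V(\BQ):\eta(\UU_\BZ x)\subset\BZ\}
$$
is a $G$--module over $\BZ$ and has a basis of weight vectors
\cite[\S27]{Hu}. At a finite place we give $V(\BC_v)$ the norm with unit
ball $V_\BZ\otimes\OO_v$, and we put $U_v=G(\OO_v)$. At an infinite place
we take $U_v=U$, compatible with $T$, and a $U$--invariant Hermitian
norm. Exterior powers carry the induced norms.

By the Cartan decomposition, each $a\in G(\BC_v)$ lies in $U_va_0U_v$ for
some $a_0\in T(\BC_v)$. Define $\kappa$ by
$\log|\mu(a_0)|_v=\langle\mu,\kappa\rangle$ for all weights $\mu$, and put
$\ell_v(a)=|\kappa|=\ell_v(a^{-1})$. Each of $\ell_v(a)$ and
$\log\|a\|_v$ is at most $C$ times the other plus $C\iota_v$. The norm of
$a$ on $\bigwedge^jV$ is at most $e^{Cnj\ell_v(a)}$.

Let $W\le V$ have dimension $j\ge1$ and Pl\"ucker vector
$\omega\in\bigwedge^jV$. Its {\it volume function} at $v$ is
$$
 \Phi_v(a)=\Phi_{v,W}(a)=\log\frac{\|a\omega\|}{\|\omega\|}.
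$$
For subspaces of equal dimension, $\partial(W,W')=\dim W-\dim(W\cap W')$
is a $G$--invariant distance, and $\dim(W+W')=\dim W+\partial(W,W')$.

\begin{lem}\label{lem:additive}
For all $a,g\in G(\BC_v)$,
$$
 |\Phi_v(ag)-\Phi_v(a)-\Phi_v(g)|\le Cn\,\partial(W,gW)\,\ell_v(a).
$$
\end{lem}

\begin{proof}
Let $W_0=W\cap gW$. The difference $\Phi_{v,W}(a)-\Phi_{v,W_0}(a)$ is the
logarithm of the volume distortion of the induced map
$W/W_0\to aW/aW_0$, for the quotient norms. This map and its inverse
have norm at most $e^{Cn\ell_v(a)}$, so the difference is at most
$Cn\,\partial(W,gW)\ell_v(a)$ in absolute value. The same holds with $gW$
in place of $W$. Finally $\Phi_{v,gW}(a)=\Phi_v(ag)-\Phi_v(g)$.
\end{proof}

\section{Reduction to the arithmetic setting}

In this section we deduce Theorem \ref{thm1} and Corollary
\ref{cor:absolute} from Theorem \ref{thm2}. Adding inverses and $1$ to
$S$ does not affect dimension expansion, so we assume that this has been
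done.

\begin{lem}\label{lem:spec1}
Let $R\subset\BF$ be a subring, $\sigma:R\to\overline\BQ$ a homomorphism
and $S\subset G(R)$. If $\sigma(S)$ is an $\epsilon$--dimension expander
on $V(\overline\BQ)$, then so is $S$ on $V(\BF)$.
\end{lem}

\begin{proof}
Extend $\sigma$ to a valuation ring $\OO$ of $\BF$, with the maximal
ideal as kernel. For a subspace $W$, the module $W\cap(V_\BZ\otimes\OO)$
is a direct summand of $V_\BZ\otimes\OO$. Its image therefore spans a
subspace $\overline W\le V(\overline\BQ)$ of the same dimension as $W$.
Since $\overline{W\cap sW}\subset\overline W\cap\sigma(s)\overline W$, we
have $\partial(\overline W,\sigma(s)\overline W)\le\partial(W,sW)$.
\end{proof}

\begin{lem}\label{lem:spec2}
For a finitely generated subring $R\subset\BF$ there is $m\ge1$ with the
following property. If $S\subset G(R)$ is finite and generates a Zariski
dense subgroup, then the same is true of $\sigma(S)$ for some
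$\sigma:R\to\overline\BZ[1/m]$. If $\langle S\rangle$ has a
transcendental adjoint trace, then $\hh(\sigma(S))$ can be made
arbitrarily large.
\end{lem}

\begin{proof}
By Noether normalization, for some $m$ the ring $R[1/m]$ is a finite
module over a polynomial ring $\BZ[1/m][t_1,\ldots,t_i]$. Consider the
homomorphisms $\sigma$ that send each $t_a$ to an integer. Their values
lie in $\overline\BZ[1/m]$ and generate number fields of bounded degree.

The group $\Ad\langle S\rangle$ spans $\End(\mathfrak g)$. This property
is preserved by $\sigma$ whenever $\sigma(t)$ avoids a certain
hypersurface. An infinite subgroup with this property is Zariski dense,
because the Lie algebra of its closure is a non-zero invariant subspace.
So it suffices to keep the group infinite.

The group $\Ad\langle S\rangle$ has infinitely many traces, since it is
infinite and spans $\End(\mathfrak g)$. If all of them are algebraic,
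$\sigma$ is injective on them and we are done. If a trace $\tau$ is
transcendental, its minimal polynomial over $\BZ[1/m][t]$ has a
non-constant coefficient. We can choose $\sigma(t)$ off the hypersurface
so that this coefficient, and hence some complex root, is arbitrarily
large. By the lying-over theorem we can arrange that $\sigma(\tau)$ is
that root. As the degrees are bounded, $\hh(\sigma(S))$ is then
arbitrarily large. In particular the group is infinite.
\end{proof}

If $S\subset G(\overline\BZ[1/m])$, then
$w(S)\le\sum_{p\mid m}\log p/(p-1)$. Together with Theorem \ref{thm:gap}
this gives part (1) of Corollary \ref{cor:absolute}. The two lemmas then
give Theorem \ref{thm1} and part (3).

For part (2), let $v\mid p$ satisfy $R_v(S)>1$. By Shirshov's theorem
\cite[\S4.2]{Ro}, if all words of length at most $2r$ in $S$ had integral
eigenvalues, then $\langle S\rangle$ would be bounded at $v$. Hence one
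of these words has an eigenvalue of absolute value at least
$p^{1/(r[K:\BQ])}$. It follows that
$w_v\le\log p\le2r^2[K:\BQ]\log R_v(S)$, and so
$w(S)\le2r^2[K:\BQ]\hh(S)$.

\section{Rank versus energy}\label{sec:energy}

Here we prove Theorem \ref{thm:iso}. Let $X=U/(U\cap P)$ be the orbit of
the highest weight line, with its invariant probability measure and the
Riemannian distance $d$ induced from $U$. Only finitely many spaces $X$
occur. For $x\in X$, let $u_x$ be a unit vector on the line $x$. By
Schur's lemma,
\begin{equation}\label{eq:schur}
 N\int_Xu_xu_x^*\,dx=1 .
\end{equation}
Following Berezin \cite{Be}, we attach to an operator $A$ its {\it
symbol} $\mathsf s(A)(x)=\langle Au_x,u_x\rangle$. The map
$\mathsf s:\End(V)\to L^2(X,N\,dx)$ is equivariant. It is also injective,
because $\langle Agx_0,g'x_0\rangle$ is holomorphic in $g$ and
antiholomorphic in $g'$, hence determined by its values for $g=g'$. Its
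adjoint is $\psi\mapsto T_\psi=N\int\psi(x)u_xu_x^*\,dx$.

Let $\Pi$ be an orthogonal projection of rank $j$. Write $\EE=\EE(\Pi)$
and $\varphi=\mathsf s(\Pi)$, so that $0\le\varphi\le1$ and
$N\int\varphi=j$. We will see that small energy makes $\varphi$ close to
an indicator function, and also close to a constant.

\subsection{Three estimates}

\begin{lem}\label{lem:moment}
For a projection of any rank $j$,
$$
 N^2\iint d(x,y)^2|\langle\Pi u_x,u_y\rangle|^2\,dx\,dy
 \le C\Big(\frac jn+\frac{\EE}{n^2}\Big).
$$
\end{lem}

\begin{proof}
Let $H_a=-i\xi_a$, $m_a(x)=\langle H_au_x,u_x\rangle$ and
$r_a(x)=(H_a-m_a(x))u_x$. The map $m=(m_a)$ identifies $X$ with the
coadjoint orbit of $\lambda$. As $\lambda/n$ stays in a compact subset of
an open face of the Weyl chamber, $|m(x)-m(y)|\ge cn\,d(x,y)$.

The Casimir operator $\sum H_a^2$ equals
$|\lambda|^2+2\langle\lambda,\rho\rangle$, so
$\sum_a\|r_a(x)\|^2=2\langle\lambda,\rho\rangle$. By Schur's lemma,
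$$
 \sum_aN\int r_a(x)r_a(x)^*\,dx=2\langle\lambda,\rho\rangle\le Cn .
$$
Now
\begin{multline*}
 (m_a(x)-m_a(y))\langle\Pi u_x,u_y\rangle\\
 =\langle[\Pi,H_a]u_x,u_y\rangle-\langle\Pi r_a(x),u_y\rangle
 +\langle\Pi u_x,r_a(y)\rangle .
\end{multline*}
Square, sum over $a$ and integrate against $N^2dx\,dy$. By
\eqref{eq:schur} the three terms on the right contribute $\EE$, at most
$Cnj$, and at most $Cnj$.
\end{proof}

\begin{lem}\label{lem:indicator}
We have $j-N\int\varphi^2\le C\EE/n$.
\end{lem}

\begin{proof}
The operator $B=\mathsf s\mathsf s^*$ is the symmetric Markov operator
with kernel $N|\langle u_x,u_y\rangle|^2$. Write
$\mathsf s=J|\mathsf s|$, where $J$ is an equivariant isometry, and put
$f=J\Pi$. In $L^2(X,N\,dx)$ we have $\|f\|^2=j$,
$\sum_a\|\xi_af\|^2=\EE$ and $\langle Bf,f\rangle=\|\varphi\|^2$. Lift $f$
to $U$ and let $o$ be the base point of $X$. Then
$$
 j-\|\varphi\|^2=\frac12\int_UN|\langle u_o,u_{go}\rangle|^2\,
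 \|f-f(\cdot\,g)\|^2\,dg .
$$
The left and right Casimir operators on $U$ coincide, so
$\|f-f(\cdot\,g)\|^2\le C\,d(o,go)^2\EE$. Lemma \ref{lem:moment} for the
identity operator gives
$\int N|\langle u_o,u_y\rangle|^2d(o,y)^2dy\le C/n$.
\end{proof}

The next estimate uses the commutator identity behind Kubo's formula
for the Hall conductance (compare \cite{ASS}).

\begin{lem}\label{lem:current}
For every Lipschitz function $\psi$ on $X$ and every $a$,
$$
 \Big|N\int\varphi\cdot\xi_a\psi\Big|\le
 C\,\Lip(\psi)\Big(\frac\EE n\Big)^{1/2}\Big(j+\frac\EE n\Big)^{1/2}.
$$
\end{lem}

\begin{proof}
Let $Z=[\Pi,\xi_a]$. By equivariance and integration by parts, the left
hand side is $|\tr(ZT_\psi)|$. Since $\Pi$ is a projection, $Z$ is off
diagonal with respect to $\Pi$. Thus $Z=[\Pi,[\Pi,Z]]$ and
$\|[\Pi,Z]\|_{HS}=\|Z\|_{HS}$, and therefore
$$
 |\tr(ZT_\psi)|=|\tr([\Pi,Z][\Pi,T_\psi])|
 \le\EE^{1/2}\|[\Pi,T_\psi]\|_{HS}.
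$$
The map $y\mapsto\big(g\mapsto\sqrt N\langle y,gu_o\rangle\big)$ embeds
$V$ isometrically in $L^2(U)$. Under this embedding $T_\psi$ is the
compression of multiplication by $\psi$, and $[\Pi,T_\psi]$ is the
compression of $[\Pi,\psi]$, where $\Pi$ is extended by zero. Hence
$$
 \|[\Pi,T_\psi]\|_{HS}^2\le
 N^2\iint|\psi(x)-\psi(y)|^2|\langle\Pi u_x,u_y\rangle|^2\,dx\,dy,
$$
and Lemma \ref{lem:moment} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:iso}}
We use Lipschitz truncation \cite[\S6.6]{EG}. For a smooth function
$\psi$ on $X$ and $\Lambda>0$, there is a $C\Lambda$--Lipschitz function
$\psi'$ that agrees with $\psi$ outside a set of measure at most
$C\Lambda^{-2}\int|\nabla\psi|^2$. Outside that set the two gradients
agree almost everywhere.

Let $\theta=j/N\le\frac12$. Solve $\sum_a\xi_a^2f=\varphi-\theta$ and put
$\psi_a=\xi_af$. Since $\sum\xi_a^2$ commutes with each $\xi_b$,
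$$
 \sum_{a,b}\int|\xi_b\psi_a|^2=\int(\varphi-\theta)^2\le\theta .
$$
Let $\psi'_a$ be the truncation of $\psi_a$ at level $\Lambda$. The
exceptional set has measure at most $C\theta/\Lambda^2$, so the
Cauchy--Schwarz inequality gives
$\int|\xi_a(\psi_a-\psi_a')|\le C\theta/\Lambda$. As $0\le\varphi\le1$,
$$
 \int\varphi(\varphi-\theta)=\sum_a\int\varphi\cdot\xi_a\psi_a
 \le\sum_a\Big|\int\varphi\cdot\xi_a\psi_a'\Big|+\frac{C\theta}\Lambda .
$$
Multiply by $N$. By Lemma \ref{lem:indicator} the left hand side becomes
at least $j/2-C\EE/n$. Take for $\Lambda$ a large constant and apply
Lemma \ref{lem:current}. We get
$$
 \frac j4\le C\,\frac\EE n+
 C\Big(\frac\EE n\Big)^{1/2}\Big(j+\frac\EE n\Big)^{1/2},
$$
which forces $\EE/n\ge cj$. \qed

\section{Linear growth of volume functions}\label{sec:growth}

The purpose of this section is to prove:

\begin{thm}\label{thm:growth}
Let $W\le V(\BC_v)$ have dimension $1\le j\le N/2$. For every
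$a\in G(\BC_v)$,
$$
 \sup_{g\in U_v}\Phi_v(ag)\ge nj\,\big(c\,\ell_v(a)-Cw_v\big).
$$
\end{thm}

\subsection{The infinite places}
The function $\Phi_v$ is defined on the symmetric space
$U\backslash G(\BC)$. Let $\Pi$ be the orthogonal projection onto $gW$
and let $H\in i\,\mathrm{Lie}(U)$. The second derivative of
$t\mapsto\Phi_v(e^{tH}g)$ at $0$ is twice the variance of $H$ in the
state $g\omega$, namely
$$
 2\|(1-\Pi)H\Pi\|_{HS}^2=\|[H,\Pi]\|_{HS}^2 .
$$
So the Laplacian of $\Phi_v$ at $Ug$ is $\EE(\Pi)$, which is at least
$cnj$ by Theorem \ref{thm:iso}. For a small constant $c'$, the function
$\Phi_v-c'nj\,\ell_v^2$ is thus subharmonic on the unit ball. It vanishes
at the center, so $\Phi_v\ge c'nj$ at some point of the unit sphere.

Put $\Psi(\kappa)=\max_{g\in U}\Phi_v(e^\kappa g)$. This function is
convex and $\WW$--invariant, $\Psi(0)=0$, and we have just found a unit
vector $\kappa_0$ with $\Psi(\kappa_0)\ge c'nj$. By \eqref{eq:weyl}, the
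convex hull of $\WW\kappa$ contains $0$ and $c|\kappa|\kappa_0$. Hence
$\Psi(\kappa)\ge0$ always, and if $c|\kappa|\ge1$ then
$$
 \Psi(\kappa)\ge\Psi(c|\kappa|\kappa_0)\ge cc'nj|\kappa| .
$$
This proves Theorem \ref{thm:growth} for $v\mid\infty$.

\subsection{Comparison of lattices}
Let $\se_1,\ldots,\se_k$ be the Chevalley root vectors of the unipotent
radical of $P$, and let $\sff_1,\ldots,\sff_k$ be the opposite ones. For
$b\in\BN^k$ write $\se^b=\se_1^{b_1}\cdots\se_k^{b_k}$, and similarly
$\sff^b$. The {\it depth} of a weight $\mu$ is the height of
$\lambda-\mu$. All weights of $V$ have depth at most $C_0n$, for a
constant integer $C_0$.

Let $\dep(b)\ge|b|=\sum b_i$ be the height of the weight of $\se^b$. The
vector $\sff^bx_0$ has depth $\dep(b)$, and the form $\eta\se^b$ factors
through the projection to that depth. Both vanish if $\dep(b)>C_0n$. By
the Poincar\'e--Birkhoff--Witt theorem, the vectors $\sff^bx_0/b!$ span
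$\UU_\BZ x_0$, and the forms $\eta\se^b/b!$ span the lattice dual to
$V_\BZ$. In particular, over any valued extension of $\BC_v$ with $v$
finite,
\begin{equation}\label{eq:jets}
 \max_b|\eta(\se^by)|\le\|y\|\le e^{Cnw_v}\max_b|\eta(\se^by)| .
\end{equation}
We also need the dual estimate.

\begin{lem}\label{lem:lattice}
Let $v$ be finite. Over any valued extension of $\BC_v$, every $y\in V$
can be written as $\sum_bc_b\sff^bx_0$ with
$\max|c_b|\le e^{Cnw_v}\|y\|$.
\end{lem}

\begin{proof}
It suffices to show that $AV_\BZ\subset\UU_\BZ x_0$ for an integer of the
form $A=c_0^{Cn}((Cn)!)^C$, with $c_0$ depending only on $G$.

Fix a cocharacter $\chi$ and write
$$
 \prod_{\sigma\in\WW}\big(t-\langle\sigma(\nu+\rho),\chi\rangle\big)
 =\sum_ip_i(\nu)t^i .
$$
By Harish-Chandra's theorem \cite[\S23]{Hu}, each $p_i$ is the Cartan
part of a central element $p_i+\sum_{\beta>0}y_{i\beta}\se_\beta$ of the
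enveloping algebra over $\BQ$. This element acts on $V$ by
$p_i(\lambda)$. Choose $c_0$ with all $c_0y_{i\beta}\in\UU_\BZ$. If
$x\in V_\BZ$ has weight $\mu$, then
$(p_i(\lambda)-p_i(\mu))x=\sum_\beta y_{i\beta}\se_\beta x$. Multiply by
$t^i$, where $t=\langle\mu+\rho,\chi\rangle$, and sum over $i$. Since
$\sum p_i(\mu)t^i=0$, we obtain
\begin{equation}\label{eq:recursion}
 c_0\prod_{\sigma\in\WW}\langle\mu+\rho-\sigma(\lambda+\rho),\chi\rangle
 \cdot x\ \in\ \sum_{\beta>0}\UU_\BZ\,\se_\beta x .
\end{equation}

If $\mu\ne\lambda$, then $|\mu+\rho|<|\lambda+\rho|$, so the vectors
$\mu+\rho-\sigma(\lambda+\rho)$ are non-zero. Hence the product in
\eqref{eq:recursion} is non-zero for some $\chi$ in a finite family that
depends only on $G$. We use $\chi=2\rho^\vee$ whenever possible. This
fails for at most $|\WW|$ values of the depth of $\mu$, and for those we
use another member of the family.

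Now iterate \eqref{eq:recursion} until the weight $\lambda$ is reached.
Along any chain of steps the depth decreases strictly. For each $\sigma$,
the factors with $\chi=2\rho^\vee$ are therefore distinct non-zero
integers of size at most $Cn$, and their product divides $((Cn)!)^2$.
There are at most $|\WW|^2$ other factors, and each divides $(Cn)!$. So
the product of all the integers met along a chain divides $A$.
\end{proof}

\subsection{The finite places}
Let $\BL$ be the function field of $G$ over $\BC_v$. The group scheme $G$
is smooth with geometrically connected fibers. Hence the supremum over
$U_v$ is a multiplicative norm on $\BC_v[G]$, with unit ball $\OO_v[G]$,
and it extends to an absolute value on $\BL$. Let $\OO$ be the valuation
ring of $\BL$, let $\mathfrak m$ be its maximal ideal, and let
$\bg\in G(\OO)$ be the generic point.

For $Y$ in the Chevalley lattice of $\mathfrak g$, there is a derivation
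of $\BL$ that sends $\bg$ to $Y\bg$. It preserves $\OO_v[G]$, so it does
not increase absolute values. Call $\mathcal B\subset\BN^k$ a {\it lower
set} if it is stable under decreasing coordinates, and let
$\varepsilon_1,\ldots,\varepsilon_k$ be the standard basis of $\BN^k$.

\begin{lem}\label{lem:lower}
Let $E$ be a finite dimensional $\BC_v$--space, and let
$(\theta_b)_{b\in\BN^k}$ span $E\otimes\BL$, with $\theta_b=0$ for almost
all $b$. Suppose that $D_1,\ldots,D_k$ are derivations as above and that
$$
 D_i\theta_b\in\theta_{b+\varepsilon_i}+\sum_{|b'|\le|b|}\BZ\theta_{b'} .
$$
Then $\mathcal M=\sum_b\OO\theta_b$ has a basis
$(\theta_b)_{b\in\mathcal B}$ indexed by a lower set $\mathcal B$.
\end{lem}

\begin{proof}
The module $\mathcal M$ is free of rank $\dim E$, and each $D_i$
preserves $\mathcal M$ and $\mathfrak m\mathcal M$. Order $\BN^k$ by $|b|$
and then lexicographically. Let $\mathcal B$ consist of those $b$ for
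which $\theta_b$ is not a combination of earlier terms modulo
$\mathfrak m\mathcal M$. By Nakayama's lemma it indexes a basis. If
$b\notin\mathcal B$, applying $D_i$ to the corresponding relation shows
that $b+\varepsilon_i\notin\mathcal B$.
\end{proof}

Put $W'=\bg(W\otimes\BL)$. Let $\pi_{\le t}$ and $\pi_{>t}$ be the
projections of $V$ onto the sums of the weight spaces of depth $\le t$
and $>t$. We fix a constant $\delta>0$ so small that
$2\delta n(C_0n+1)^{k-1}<N/2$ for all $n$.

\begin{lem}\label{lem:two}
$(1)$ There is a subspace $W_1\le W'$ of dimension $j_1\ge cj$ on which
$\|\pi_{\le\delta n}x\|\ge e^{-Cnw_v}\|x\|$.

$(2)$ For all $x\in W'$ we have
$\|\pi_{>2\delta n}x\|\ge e^{-Cnw_v}\|x\|$.
\end{lem}

\begin{proof}
(1) Apply Lemma \ref{lem:lower} to $E=W^*$ and
$\theta_b=\eta\se^b\bg|_W$, with the derivations attached to the $\se_i$.
We get a lower set $\mathcal B$ with $j$ elements. By \eqref{eq:jets},
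$$
 \|x\|\le e^{Cnw_v}\max_{b\in\mathcal B}|\eta(\se^bx)|\qquad(x\in W').
$$
Let $l=\lceil C_0/\delta\rceil$. The map $b\mapsto\lfloor b/l\rfloor$
sends $\mathcal B$ into $\{b\in\mathcal B:\dep(b)\le\delta n\}$, and its
fibers have at most $l^k$ elements. So this subset has at least $j/l^k$
elements. Take for $W_1$ the common kernel in $W'$ of the forms
$\eta\se^b$ with $b\in\mathcal B$ and $\dep(b)>\delta n$.

(2) Apply Lemma \ref{lem:lower} to $E=V/W$ and
$\theta_b=\bg^{-1}\sff^bx_0\bmod W$, with the derivations attached to the
$-\sff_i$. The lower set $\mathcal B\subset[0,C_0n]^k$ now has
$N-j\ge N/2$ elements. If $b\notin\mathcal B$, every $b'\in\mathcal B$
has $b'_i<b_i$ for some $i$, so $|\mathcal B|\le|b|(C_0n+1)^{k-1}$. By
the choice of $\delta$, the set $\mathcal B$ therefore contains every $b$
with $\dep(b)\le2\delta n$.

Let $x\in W'$ and $y=\pi_{\le2\delta n}x$. Write $y=\sum c_b\sff^bx_0$,
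the sum being over $\dep(b)\le2\delta n$. By Lemma \ref{lem:lattice} we
can also write $y-x=\sum c_b'\sff^bx_0$ with
$\max|c_b'|\le e^{Cnw_v}\|y-x\|$. Then
$\sum c_b\theta_b=\sum c_b'\theta_b$, and the left hand side involves
only members of a basis of $\mathcal M$. Hence
$$
 \|y\|\le\max|c_b|\le\max|c_b'|\le e^{Cnw_v}\|\pi_{>2\delta n}x\| .
 \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth} for finite $v$]
Normalize $\|\omega\|=1$. Choose a basis of $V_\BZ$ made of weight
vectors, and let $\omega'_{\mathcal A}$ denote the Pl\"ucker coordinates
of $\bg\omega$. By Lemma \ref{lem:two}(2), there is a set $\mathcal A$ of
$j$ basis vectors, all of depth $>2\delta n$, with
$|\omega'_{\mathcal A}|\ge e^{-Cnjw_v}$.

The space $W'$ is then a graph over the coordinates in $\mathcal A$. Let
$\Theta$ be the linear map sending these coordinates of $x\in W'$ to
$\pi_{\le\delta n}x$. By Lemma \ref{lem:two}(1), $\Theta$ has a
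$j_1\times j_1$ minor of absolute value at least $e^{-Cnj_1w_v}$. This
minor equals $\pm\omega'_{\mathcal A'}/\omega'_{\mathcal A}$, where
$\mathcal A'$ is obtained from $\mathcal A$ by replacing $j_1$ of its
elements with vectors of depth $\le\delta n$. The total depths of
$\mathcal A$ and $\mathcal A'$ differ by at least $j_1\delta n\ge cnj$.
So one of the two sets has a total weight $\nu$ with $|\nu|\ge cnj$. For
the component of weight $\nu$ we have shown that
$$
 \sup_{g\in U_v}\|(g\omega)_\nu\|\ge e^{-Cnjw_v}.
$$
The same holds for every $\sigma\nu$, since $\WW$ has representatives in
$U_v$. If $\kappa$ is the Cartan projection of $a$, it follows that
$$
 \sup_{g\in U_v}\Phi_v(ag)\ge
 \max_{\sigma\in\WW}\langle\sigma\nu,\kappa\rangle-Cnjw_v ,
$$
and \eqref{eq:weyl} concludes the proof.
\end{proof}

\section{Construction of the test elements}\label{sec:test}

We now prove Theorem \ref{thm2}. By Theorem \ref{thm:gap} we may
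conjugate $S$ so that $h(S)\le C\hh(S)$. Let $W$ have dimension
$1\le j\le N/2$, and let $K$ be a number field over which $S$ and $W$ are
defined. Theorem \ref{thm:growth} involves a supremum over $U_v$, whereas
we know how to control $\Phi_v$ only along short words in $S$. The first
three steps bridge this gap.

\subsection{Step 1: interpolation}
It is classical that a polynomial cannot vanish to an order proportional
to its degree at many points in general position (see \cite{Wa}). We
need a version with bounds. For a polynomial over $\BC_v$, let $\|f\|$ be
the largest absolute value of a coefficient.

\begin{lem}\label{lem:interp}
Let $Z\subset\BC_v^q$ be a set of $\binom{d+q}{q}$ points, and suppose
there are polynomials $L_z$ $(z\in Z)$ of degree at most $d$ with
$L_z(z')=\delta_{zz'}$. Let $\Delta\ge\iota_v$ be such that $e^\Delta$
bounds the coordinates of the points and the coefficients of the $L_z$.
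Let $D,m\ge1$ be integers with $dm>3^{q}q!^2D$. Then every polynomial $f$
of degree at most $D$ satisfies
$$
 \|f\|\le e^{C'm\Delta}J,
$$
where $J$ is the largest absolute value of a Taylor coefficient of $f$
of order $<m$ at a point of $Z$, and $C'$ depends only on $d$ and $q$.
\end{lem}

\begin{proof}
We may assume $f\neq0$. Consider the polynomials $\sum_zL_z^mp_z$ with
$\deg p_z<m$. They have degree at most $E=(d+1)m$. At a point $z\in Z$,
all terms but $L_z^mp_z$ vanish to order $m$, and $L_z(z)=1$. So the sum
determines each $p_z$, and these polynomials form a space of dimension
at least $(dm)^q/q!^2$.

The products $f\phi$ with $\deg\phi\le E-D$ have codimension at most
$D(E+1)^{q-1}\le D(3dm)^{q-1}$ among polynomials of degree at most $E$.
Hence $f\phi=\sum_zL_z^mp_z$ for some $\phi\ne0$.

The polynomial $p_z$ is the Taylor expansion of $f\phi L_z^{-m}$ at $z$,
truncated below order $m$. On a polydisc of radius $e^{-C'\Delta}$ about
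$z$ we have $|L_z|\ge2^{-\iota_v}$. Cauchy's estimates then bound the
relevant Taylor coefficients of $L_z^{-m}$ by $e^{C'm\Delta}$. Thus
$\|p_z\|$, and therefore $\|f\phi\|$, is at most
$e^{C'm\Delta}J\|\phi\|$, after increasing $C'$. Finally
$\|f\|\|\phi\|\le e^{qE\iota_v}\|f\phi\|$ by the lemmas of Gauss and
Gelfond \cite[\S1.6]{BoG}.
\end{proof}

\subsection{Step 2: the choice of the words}
Let $\Omega\subset G$ be the big cell. It is the image of an open
embedding $\gamma$, defined over $\BZ$, of a product of $q$ copies of
$\mathbb G_a$ and $\mathbb G_m$. Write $z(g)\in\mathbb A^q$ for the
coordinates of $g\in\Omega$. Fix an integer $d$, to be specified in Step
3 in terms of $G$ and $M$.

The complement of $\Omega$ is the zero set of a regular function.
Multiplying the monomials $z^\alpha$, $|\alpha|\le d$, by a fixed power
of that function gives independent regular functions on $G$ that vanish
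off $\Omega$. They lie in a translation invariant space of some finite
dimension $m_0$. The subspaces of this space that vanish on $S^i$
decrease with $i$. Once two consecutive ones agree they are invariant
under $\langle S\rangle$, hence zero by Zariski density. So our functions
remain independent on $S^{m_0}$. This is the linear form of the escape
lemma of \cite{EMO}, as in \cite{BB1}.

We can therefore pick a set $\Sigma\subset S^{m_0}\cap\Omega$ of
$\binom{d+q}{q}$ elements such that $Z=z(\Sigma)$ admits polynomials
$L_z$ as in Lemma \ref{lem:interp}. Let $e^{\Delta_v-\iota_v}$ be the
maximum of $1$ and the absolute values of the following numbers: the
matrix entries of the elements of $\Sigma$, their coordinates, the
inverses of their $\mathbb G_m$--coordinates, and the coefficients of the
$L_z$. These are the values of boundedly many fixed rational functions
at the entries of $\Sigma$. Hence
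\begin{equation}\label{eq:Delta}
 \sum_vd_v\Delta_v\le C(1+h(S)).
\end{equation}

\subsection{Step 3: detecting the growth}

\begin{prop}\label{prop:test}
For a suitable constant $d$ the following holds. For every place $v$ and
every $a\in G(\BC_v)$ there is $g\in\Sigma$ with
$$
 \Phi_v(ag)\ge nj\,\big(c\,\ell_v(a)-C(\Delta_v+w_v)\big).
$$
\end{prop}

\begin{proof}
Normalize $\|\omega\|=1$ and write $\ell=\ell_v(a)$. Multiply
$a\gamma(z)\omega$ by a monomial in the $\mathbb G_m$--coordinates to
obtain a vector valued polynomial $Q(z)$ of degree at most $D=C_1nj$. Let
$\|Q\|$ be the largest norm of a coefficient. We claim that
\begin{equation}\label{eq:BW}
 \sup_{g\in U_v}\|ag\omega\|\le e^{CD\iota_v}\|Q\| .
\end{equation}
For finite $v$ this holds because $\Omega$ is dense in the special fiber
of $G$. For infinite $v$, take unipotent one-parameter subgroups whose
generators span $\mathfrak g$. A long enough product of them is a fixed
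polynomial map to $G(\BC)$ which sends $0$ to $1$ and the unit polydisc
onto a set containing $U$. Composing it with $g\mapsto ag\omega$ gives a
polynomial of degree at most $CD$. The maximum of this polynomial on the
unit polydisc is at most $e^{CD}$ times its maximum on a fixed small
polydisc. The image of the small polydisc lies in a fixed compact subset
of $\Omega$, and \eqref{eq:BW} follows.

Next let $g\in\Sigma$. Suppose that $z$ is within distance
$e^{-C_2\ell-C\Delta_v}$ of $z(g)$, where $C_2$ is large in terms of $G$
alone. Then $\gamma(z)=g'g$, and $g'$ is so close to $1$ that
$\ell_v(ag'a^{-1})\le C\iota_v$. Hence
$\|Q(z)\|\le e^{CD\Delta_v}\|ag\omega\|$. Let $0<\tau<1$ and
$m=\lceil\tau D\rceil$. By Cauchy's estimates, the Taylor coefficients of
$Q$ of order $<m$ at $z(g)$ have norm at most
$$
 e^{C_2\tau D\ell+CD\Delta_v}\|ag\omega\| .
$$
Choose the constant $\tau$ so that $C_1C_2\tau$ is less than half of the
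constant $c$ in Theorem \ref{thm:growth}. Then choose
$d>3^qq!^2/\tau$. Lemma \ref{lem:interp}, applied to the compositions of
$Q$ with linear forms of norm one, gives
$$
 \log\|Q\|\le\max_{g\in\Sigma}\Phi_v(ag)+C_1C_2\tau\,nj\ell+Cnj\Delta_v .
$$
Together with \eqref{eq:BW} and Theorem \ref{thm:growth}, this proves the
proposition.
\end{proof}

\subsection{Step 4: conclusion}
Put $t=\max_{s\in S}\partial(W,sW)$, so that $\partial(W,gW)\le it$ for
$g\in S^i$. Let $m_1\ge m_0$ be an integer, and suppose that
$t\le c_*j/m_1$, where $c_*$ is a small constant.

For $g\in\Sigma$ we have $\Phi_v(g)\le Cnj\Delta_v$. Lemma
\ref{lem:additive} therefore gives
$$
 \Phi_v(ag)\le\Phi_v(a)+Cnj\Delta_v+Cc_*nj\,\ell_v(a).
$$
If $c_*$ is small enough, Proposition \ref{prop:test} now shows that for
{\it every} $a\in G(\BC_v)$,
\begin{equation}\label{eq:proper}
 \Phi_v(a)\ge nj\,\big(c\,\ell_v(a)-C(\Delta_v+w_v)\big).
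\end{equation}
On the other hand, let $g\in S^{m_1}$. Lemma \ref{lem:additive} with
$a=g^{-1}$ gives
$$
 \Phi_v(g)+\Phi_v(g^{-1})\le Cc_*nj\,\ell_v(g).
$$
Compare this with \eqref{eq:proper} for $g$ and for $g^{-1}$. After
decreasing $c_*$ once more we find $\ell_v(g)\le C(\Delta_v+w_v)$, with
$C$ independent of $m_1$. Consequently
$$
 m_1\log R_v(S)\le\log\|S^{m_1}\|_v\le C(\Delta_v+w_v).
$$
Sum over the places with $R_v(S)>1$. By \eqref{eq:Delta} and Theorem
\ref{thm:gap},
$$
 m_1\hh(S)\le C\big(1+h(S)+w(S)\big)\le C_*\big(\hh(S)+w(S)\big).
$$
This is false when $m_1$ is the least integer greater than both $m_0$ and
$C_*(1+w(S)/\hh(S))$. For that value we must have $t>c_*j/m_1$, which is
the assertion of Theorem \ref{thm2}. \qed

\section{Some applications}\label{sec:applications}

\subsection{Polynomials in one variable}
Every irreducible representation of $\SL_2$ is covered by our results.
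Applying Corollary \ref{cor:absolute} to the usual generators of
$\SL_2(\BZ)$ gives a dimension expander that is particularly easy to
write down.

\begin{cor}
There is an absolute constant $\epsilon>0$ such that, for every $n$, the
two operators
$$
 f(x)\mapsto f(x+1),\qquad f(x)\mapsto x^nf(-1/x)
$$
form an $\epsilon$--dimension expander on the complex polynomials of
degree at most $n$. The same $\epsilon$ works for any finite set of
M\"obius transformations in $\SL_2(\BQ)$ or $\SL_2(\overline\BZ)$ that
generates a non-virtually solvable group.
\end{cor}

\subsection{Hilbert functions and uniform non-amenability}
Let $X=G/P$ be embedded in projective space by a dominant weight
$\lambda$. For a closed subscheme $Y\subset X$, let $H_Y(n)$ be the number
of independent conditions that $Y$ imposes on forms of degree $n$.

\begin{cor}\label{cor:hilbert}
Let $\Gamma\le G(\BF)$ be finitely generated. There is
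$\epsilon=\epsilon(\Gamma,\lambda)>0$ with the following property. For
every finite $S\subset\Gamma$ generating a Zariski dense subgroup, every
$Y$, and every $n\ge1$ with $H_Y(n)\le\frac12H_X(n)$, some $s\in S$
satisfies
$$
 H_{Y\cup sY}(n)\ge(1+\epsilon)H_Y(n).
$$
\end{cor}

\begin{proof}
The forms of degree $n$ on $X$ make up the dual of the irreducible
representation with highest weight $n\lambda$. Let $W$ be the annihilator
of those that vanish on $Y$. Then $\dim W=H_Y(n)$ and
$\dim(W+sW)=H_{Y\cup sY}(n)$. All the weights $n\lambda$ are
$M$--balanced for a single $M$, so Theorem \ref{thm1} applies.
\end{proof}

If $Y$ is finite and $n$ is large, this reads
$|Y\cup sY|\ge(1+\epsilon)|Y|$. Taking for $Y$ the image of a finite
subset of $\Gamma$ under a general orbit map, we recover the uniform
isoperimetric inequality of \cite{BG} for $\Gamma$ modulo its center.
That inequality is thus the limiting case $n\to\infty$ of Corollary
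\ref{cor:hilbert}, which holds in every degree.

\subsection{General linear groups}
A finitely generated, non-virtually solvable linear group in
characteristic zero has a finite index subgroup that maps onto a Zariski
dense subgroup of a simple adjoint group. Lift this image to the simply
connected cover, and use the highest weights $2n\rho$, which lie in the
root lattice. Theorem \ref{thm1} yields:

\begin{cor}
Let $\Gamma$ be a finitely generated linear group in characteristic zero
which is not virtually solvable. Then there are a finite index subgroup
$\Gamma'$, a constant $\epsilon>0$ and irreducible representations $V_n$
of $\Gamma'$ with $\dim V_n\to\infty$, such that every finite generating
set of $\Gamma'$ is an $\epsilon$--dimension expander on every $V_n$.
\end{cor}

\end{document}
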